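# The growth exponent for loop-erased random walk on mated-CRT maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$, we show that loop-erased random walk on the $\gamma$-mated-CRT map has a growth exponent, equal to the image of the Euclidean exponent $5/4$ under the KPZ formula. We deduce the volume growth exponent and the spectral dimension of the uniform spanning tree of the map.

## 1 Introduction

### 1.1 Overview

Fix $\gamma\in(0,2)$, and let $(L,R)$ be a pair of two-sided standard Brownian motions with correlation $-\cos(\pi\gamma^2/4)$. The *mated-CRT map* $G$ has vertex set $\mathbb Z$. Two vertices $x<y$ are adjacent if
$$\inf_{[x-1,x]}L\ \vee\ \inf_{[y-1,y]}L\ \le\ \inf_{[x,y-1]}L,$$
or if the same holds for $R$. The edge is doubled if both conditions hold and $y>x+1$. This is a recurrent planar triangulation in the universality class of $\gamma$-Liouville quantum gravity (LQG) [GMS19, GMS21]. The value $\gamma=\sqrt{8/3}$ corresponds to uniform planar maps.

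The formula of Knizhnik, Polyakov and Zamolodchikov [KPZ88] predicts the exponents of a model on a random planar map from its exponents on a lattice; see [Gar13]. Kenyon [Ken00] proved that loop-erased random walk (LERW) on $\mathbb Z^2$ has growth exponent $5/4$, and Masson [Mas09] extended this to other lattices. The prediction is therefore that a LERW crossing a region of $G$ with $n$ vertices takes about $n^{\nu}$ steps, where $\Delta=1-\nu$ is the positive solution of
$$\frac38=\frac{\gamma^2}{4}\Delta^2+\Big(1-\frac{\gamma^2}{4}\Big)\Delta .$$
Explicitly,
$$\nu=\frac{4+\gamma^2-\sqrt{16-2\gamma^2+\gamma^4}}{2\gamma^2}.$$

In the continuum, the KPZ formula is a theorem for sets independent of the surface [DS11, RV11, GHM20], and it can fail for dependent sets [Aru15]. On planar maps it has been checked in cases where a bijection or a peeling process computes the exponent, as in [BC13]. For LERW the solvable case is the spanning-tree-weighted map, treated by Gwynne and Pfeffer [GP21].

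On mated-CRT maps, the invariance principle of Gwynne, Miller and Sheffield [GMS21] and a theorem of Yadin and Yehudayoff [YY11] imply that LERW converges to $\mathrm{SLE}_2$. This convergence ignores the number of steps. To our knowledge, even the existence of the growth exponent was open for every $\gamma$.

For random variables $X_n$, write $X_n\approx n^{\alpha}$ if $\log X_n/\log n\to\alpha$ in probability. Let $T$ be the uniform spanning tree of $G$. It is one-ended, and its infinite path from $0$ is the infinite LERW.

**Theorem 1.1.** *Let $\gamma\in(0,2)$. Let $\operatorname{Gr}(n)$ be the number of steps in the loop-erasure of simple random walk on $G$, started at $0$ and stopped on hitting $n$. Let $\operatorname{Gr}^\infty(n)$ be the number of steps of the infinite LERW from $0$ until it leaves $[-n,n]$. Then*
$$\operatorname{Gr}(n)\approx n^{\nu}\qquad\text{and}\qquad\operatorname{Gr}^\infty(n)\approx n^{\nu}.$$

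**Theorem 1.2.** *Let $B_T(k)$ be the ball of radius $k$ about $0$ in the graph metric of $T$, and let $X$ be simple random walk on $T$ from $0$. Then*
$$|B_T(k)|\approx k^{1/\nu}\qquad\text{and}\qquad \mathbf P(X_{2t}=0\mid T)\approx t^{-1/(1+\nu)}.$$
*Thus $T$ has spectral dimension $2/(1+\nu)$.*

For $\gamma=\sqrt{8/3}$ we get $\nu=(5-\sqrt{10})/4$ and spectral dimension $8/(9-\sqrt{10})$. For $\gamma=\sqrt2$ we get $\nu=1/2$, as on the tree-weighted map. As $\gamma\to0$, the spectral dimension tends to the value $16/13$ found by Barlow and Masson [BM11] on $\mathbb Z^2$. The proof uses the embedding of $G$ in LQG, and we do not treat combinatorial models such as uniform triangulations.

### 1.2 Outline of the proof of Theorem 1.1

We use the scaling limit at a large fixed ratio of scales and then multiply over scales. This scheme is due to Smirnov and Werner [SW01] for percolation and to Masson [Mas09] for LERW. On $G$ there is an additional difficulty. Most steps of the LERW are taken near exceptional points of the field, and the invariance principle, which has no rate, says nothing about small neighbourhoods of such points.

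We deal with this in Proposition 3.2. Around *every* point of a fine grid, the map behaves like its scaling limit at all but a small fraction of the scales that contain many vertices.

For the upper bound, a path of $T$ cannot enter and then leave a ball that is surrounded by a subtree of $T$. At a good scale, an annulus of ratio $A$ fails to contain such a subtree with probability at most $A^{-3/4+o(1)}$. These failures are decreasing events, so negative association lets us multiply their probabilities. No separation lemma is needed. Integrating the product against the LQG measure gives $n^{\nu}$.

For the lower bound, at a good scale every path of $T$ contains many well separated points at which the field is unusually high. Repeating this around each such point produces a branching family of $n^{\nu-o(1)}$ distinct vertices on the path.

### 1.3 Structure of the paper

Section 2 collects the known results that we use. Section 3 proves that most scales are good. Section 4 contains the spanning tree estimates at a fixed ratio of scales. The theorems are proved in Section 5.

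## 2 Definitions and background

### 2.1 A note about notation

The constants $c,C$ may vary between appearances but never depend on $n$. An event holds *with high probability* (w.h.p.) if its probability tends to $1$ as $n\to\infty$. Random $o(1)$ terms tend to $0$ in probability. Paths in trees are self-avoiding, and $A$ is always a power of $2$.

Put $Q=2/\gamma+\gamma/2$ and $a=\gamma\nu=Q-\sqrt{Q^2-5/2}$. Then
$$aQ-\frac{a^2}2=\frac54,\qquad 0<a<\gamma,\qquad \gamma(Q-a)>1. \tag{2.1}$$

### 2.2 The embedded map

Let $h$ be the circle-average embedding of a $\gamma$-quantum cone, with area measure $\mu$ and circle averages $h_r(z)$. Let $\eta$ be an independent whole-plane space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by $\mu$-mass with $\eta(0)=0$.

For real $n\ge1$, the graph $G_n$ has the *cells* $\eta[(x-1)/n,x/n]$, $x\in\mathbb Z$, as its vertices. Consecutive cells are joined by one edge. Two other cells are joined once if they share an arc of their left boundaries, and once if they share an arc of their right boundaries. By [DMS21], $G_n$ has the law of $G$, and we identify $G$ with $G_1$.

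The *position* of the vertex $x$ is $\eta(x/n)$. A path *meets* a set, or *contains* a point, if one of its cells does. We use the following facts.

**(E1)** In the unit disc $\mathbb D$ we have $h=h^0-\gamma\log|\cdot|$, where $h^0$ is a Gaussian free field (GFF) with covariance $-\log|z-w|$. Given $h$ outside a ball in $\mathbb D\setminus\{0\}$, the field inside is a zero-boundary GFF plus a harmonic function.

**(E2)** [DMS21] Let $R_b=\sup\{r:h_r(0)+Q\log r=\gamma^{-1}\log b\}$. The embedded graph $R_b^{-1}G_1$ has the law of $G_b$, and $\log R_b/\log b\to1/(\gamma(Q-\gamma))$ almost surely. Re-centring $G_1$ at a fixed vertex preserves its law up to a rotation and dilation.

**(E3)** [GMS19, §2] The unparametrized curve $\eta$ is a function of a whole-plane GFF $h'$, independent of $h$ and defined modulo a fixed constant. This function commutes with translations and dilations. The unordered collection of segments of $\eta$ in a bounded open set is determined by $h'$ on any neighbourhood of its closure.

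**(E4)** [GMS19, §2] There is $q>0$ such that w.h.p. all cells of $G_n$ meeting $B(0,1/2)$ have diameter at most $n^{-q}$.

**(E5)** Any finite part of $G_n$ can be drawn without crossings, with each edge in an arbitrarily small neighbourhood of its two cells. Indeed, $G_n$ is drawn by arcs above and below the real line. The plane carrying $\eta$ is a monotone quotient of that picture [DMS21, §8.2], and the quotient map is a uniform limit of homeomorphisms of the sphere [You48].

We call $(h,h')$ the *environment*. Define
$$\ell(z,r)=h_r(z)+Q\log r+\gamma^{-1}\log n .$$
In the coordinate $w\mapsto z+rw$, the measure $n\mu$ is $e^{\gamma\ell(z,r)}$ times the LQG measure of the *normalized field* $h(z+r\,\cdot)-h_r(z)$. So $\ell(z,r)$ is large when $B(z,r)$ should contain many cells.

### 2.3 Spanning trees

We write $T$ also for the uniform spanning tree of $G_n$. The path in $T$ between two vertices is a LERW.

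For a bounded open set $D$, identify all vertices whose cells are not contained in $D$, and call the result the boundary. Let $E(D)$ be the set of edges with at least one endpoint off the boundary. Let $F_D\subset E(D)$ be the uniform spanning tree of this wired graph, regarded as a forest in $G_n$. The *branch* of a vertex is its path in $F_D$ to the boundary. The branch of a point is that of a cell containing it.

Given the environment, we use Wilson's algorithm and two standard properties [FM92; LP16, Chapters 4 and 10].

**(T1)** The set $T\cap E(D)$ stochastically dominates $F_D$.

**(T2)** For decreasing events depending on disjoint finite sets of edges of $T$, the probability of their intersection is at most the product of their probabilities.

### 2.4 Schramm–Loewner evolution

Let $\Gamma$ be radial $\mathrm{SLE}_2$ from $\partial\mathbb D$ to $0$.

**(S1)** [LSW01] An independent Brownian motion from $0$ reaches $\partial\mathbb D$ without meeting $\Gamma$, stopped on hitting $B(0,r)$, with probability at most $Cr^{3/4}$. This is the form of the estimate used in [Mas09].

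**(S2)** [MZ19] We have $\mathbf P(\Gamma\cap B(z,r)\ne\emptyset)\le Cr^{3/4}$, uniformly for $z$ in a compact subset of $\mathbb D\setminus\{0\}$.

**(S3)** [Bef08] Almost surely $\Gamma$ is simple and all its nontrivial subarcs have Hausdorff dimension $5/4$.

**(S4)** [GHM20, §4] If a Borel set independent of a GFF has Hausdorff dimension $d\ge a^2/2$, then its set of points with $h_r(z)/\log(1/r)\to a$ almost surely has dimension $d-a^2/2$.

In the next statement, curves are compared uniformly up to reparametrization. Convergence means convergence in probability of the conditional law given the environment.

**Theorem 2.1** ([GMS21, Theorem 3.4], [YY11, Theorem 1.1]).

1. *Simple random walk on $G_n$, started at the cell of $x$, converges to Brownian motion from $x$, locally uniformly in $x$.*
2. *If $D$ is a disc and $x\in D$, then the reversed branch of $x$ in $F_D$ converges to radial $\mathrm{SLE}_2$ in $D$ towards $x$.*

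The theorem of [YY11] concerns one weighted graph with straight non-crossing edges, along a sequence of dilations. It says that if the walk from the origin, stopped on leaving $\mathbb D$, converges to Brownian motion, then its reversed loop-erasure converges to $\mathrm{SLE}_2$. Part 2 reduces to this as follows.

Pass to a subsequence along which part 1 holds almost surely. Draw a finite part of each graph using (E5), and map $(D,x)$ conformally to $(\mathbb D,0)$. Make the edges polygonal, giving conductance $k$ to each piece of an edge with $k$ pieces. This does not change the LERW on the original vertices.

Now enlarge these graphs rapidly. Place the union of the earlier ones in a face next to the starting vertex of the following one, attached by a single edge from an outermost vertex. The resulting graph satisfies the hypotheses of [YY11]. We may stop the walks on circles slightly inside $\partial D$. The remaining piece of walk has vanishing diameter, and it does not affect the limit because $\Gamma$ is simple.

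## 3 Some results for the embedded map

For $0<|z|\le1/2$ and $N\ge1$, let $\mathcal R(z,N)$ be the set of dyadic radii in $[2^{-N},|z|/4]$.

### 3.1 Oscillations of the field

Let $\Theta_0(z,r)$ be the sum of the oscillations on $B(z,3r/4)$ of the harmonic extensions of $h$ and $h'$ into $B(z,r)$. Put
$$\Theta(z,r)=\Theta_0(z,r)+|h_r(z)-h_{r/2}(z)|+\sup_{|w-z|\le r}|h_r(w)-h_r(z)|.$$

**Lemma 3.1.** *There is $C_0=C_0(\gamma)$ such that, for all such $z$ and $N$,*
$$\mathbf P\Big(\sum_{r\in\mathcal R(z,N)}\Theta(z,r)^2>C_0N\Big)\le e^{-3N}.$$

*Proof.* The function $-\gamma\log|\cdot|$ changes each $\Theta$ by a bounded amount, so we may replace $h$ by $h^0$. The square root of the sum is then a seminorm of a centred Gaussian field. By translation and scale invariance, its mean is at most $C\sqrt N$.

Evaluate $\Theta(z,2^{-i})$ on a function $f$ of finite Dirichlet energy. Let $e_j$ be the $L^2$ norm of $\nabla f$ on $\{2^{-j-1}<|x-z|<2^{-j}\}$. The trace inequality bounds the first term by $Ce_i$. Each difference of circle averages has the form $\int\nabla f\cdot\nabla\psi$, where $\psi$ is a difference of logarithmic potentials and
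$$|\nabla\psi(x)|\le \frac{Cr}{(r+|x-z|)^2},\qquad r=2^{-i}.$$
Hence $\Theta(z,2^{-i})\le C\sum_j2^{-|i-j|}e_j$. By Young's inequality, the seminorm is at most $C\|\nabla f\|_2$ on the Cameron–Martin space. Gaussian concentration finishes the proof. ∎

### 3.2 Most scales are good

Fix $\Lambda\ge16$ and concentric open annuli
$$U=\{1/\Lambda<|w|<1/4\}\Subset U_1\Subset U_2\Subset U_3=\{1/(2\Lambda)<|w|<1/2\}.$$
The *view* at $(z,r)$ is taken in the coordinate $w\mapsto z+rw$. It consists of the normalized field on $U$, the cells of $G_n$ meeting $\overline U$, and the edges between them. A *property* $\mathcal P$ is a measurable set of views. By convention, a view with a cell not contained in $U_1$ lacks every property.

**Proposition 3.2.** *For all $\Lambda\ge16$ and $\lambda>0$ there is $\delta>0$ such that the following holds. Suppose that*
$$\limsup_{n\to\infty}\mathbf P(\text{the view at }(0,1)\text{ lacks }\mathcal P)<\delta.$$
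*Then there is $\ell_0$ such that, for all $n,N\ge1$ and $0<|z|\le1/2$,*
$$\mathbf P\big(\#\{r\in\mathcal R(z,N):\ \ell(z,r)\ge\ell_0,\ \text{the view at }(z,r)\text{ lacks }\mathcal P\}>\lambda N\big)\le2e^{-3N}.$$

The near independence of a GFF across concentric annuli is well known; see [MQ20]. However, a view is not a local function of the fields, because the endpoints of its cells depend on the mass that $\eta$ has covered elsewhere. This issue is treated at one scale in [GMS21, §3.2], and we borrow the idea of making the endpoints equidistributed.

*Proof.* **Step 1: the endpoints of the cells.** In the coordinates of a view, a *strand* is a maximal segment of $\eta$ in $U_2$ that meets $\overline{U_1}$. There are finitely many strands. The *middle* of a strand runs from its first to its last visit to $\overline{U_1}$. Its *phase* is $n$ times the starting time of the middle, modulo $1$.

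Each of the two remaining parts of a strand covers an open ball in $U_2\setminus\overline{U_1}$. Choose such a ball by a fixed measurable rule, together with a smooth function $\phi\ge0$ supported in it and of unit Dirichlet norm. These balls are disjoint. Given $h'$, the coefficients $t_\phi=(h,\phi)_\nabla$ are independent standard Gaussians, independent of $h-\sum t_\phi\phi$.

Let $\mathcal D$ consist of the strands, the number $\ell=\ell(z,r)$, and the normalized field on $U_2$ with these components removed. The mass along each middle is determined by $\mathcal D$. Hence $\mathcal D$ and the phases determine whether the view has $\mathcal P$. Let $f(\mathcal D)$ be the probability that it lacks $\mathcal P$ when the phases are replaced by independent uniform variables.

For a chosen ball $B$, we have $n\mu(B)=e^{\gamma\ell}g(t_\phi)$. Here $g$ is smooth, has positive derivative, and is determined by the part of $\mathcal D$ other than $\ell$. So $g(t_\phi)$ has a density, and $n\mu(B)$ modulo $1$ becomes uniform in total variation as $\ell\to\infty$. Let $e(\mathcal D)$ be the sum of these total variation distances over the balls, truncated at $1$.

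Consider views at radii $r_1>\dots>r_k$ about $z$, with consecutive ratios at least $4\Lambda$. Let $\mathcal G$ be generated by $h'$ and by $h$ with all the chosen components removed. We claim that
$$\mathbf P(\text{all $k$ views lack }\mathcal P\mid\mathcal G)\le\prod_{j=1}^k\big(f(\mathcal D_j)+e(\mathcal D_j)\big). \tag{3.1}$$

List the strands at positive times in chronological order, followed by those at negative times in reverse order. Let $B$ be the ball of a strand that is nearer to time $0$. The phase of this strand is $\pm n\mu(B)$ plus a function of $\mathcal G$ and the coefficients of earlier strands in the list. We can therefore couple the phases successively with independent uniform variables. Each coupling fails with conditional probability equal to the corresponding total variation distance.

If a view lacks $\mathcal P$, then either it lacks $\mathcal P$ with the uniform phases, or the coupling fails at one of its strands. Specify one such alternative for each view. Each strand is then involved through at most one variable, whose conditional law given the earlier strands is $\mathcal G$-measurable. The probabilities multiply, and summing over the alternatives proves (3.1). Views with $e=1$ may simply be omitted.

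For one view, the same coupling gives
$$\mathbf P(\text{the view lacks }\mathcal P\mid\mathcal G)\ge f(\mathcal D)-e(\mathcal D). \tag{3.2}$$

**Step 2: one scale.** The quantity $f+e$ is a function of $\ell$, the normalized field on $U_3$, and $h'$ on $U_3$. Call the law of these two fields at $(0,1)$ the *reference law*. It does not depend on $n$, while $\ell(0,1)=\gamma^{-1}\log n$. By (3.2) and the hypothesis, there is $\ell_0$ such that the reference mean of $f+e$ is at most $\delta$ for every $\ell\ge\ell_0$.

Choose $M$ with $C_0/M^2\le\lambda/2$, and call $r$ *regular* if $\Theta_0(z,r)\le M$. Condition on both fields outside $B(z,r)$. This determines $\ell(z,r)$ and whether $r$ is regular. If it is, the rescaled fields are zero-boundary GFFs plus harmonic functions bounded by $M+C$ on $B(0,3/4)$.

By the Cameron–Martin formula, their laws on $U_3$ have densities bounded in $L^2$ with respect to the law of two zero-boundary GFFs. That law is absolutely continuous with respect to the reference law. So for any $\beta>0$ we can choose $\delta=\delta(\Lambda,M,\beta)$ such that the conditional mean of $f+e$ is at most $\beta$ whenever $r$ is regular and $\ell(z,r)\ge\ell_0$.

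**Step 3: many scales.** Regularity of $r_j$ and the value of $\ell(z,r_j)$ are $\mathcal G$-measurable, since the chosen balls avoid the circles $\partial B(z,r_j)$. Apply (3.1), and then Step 2 successively, starting from the smallest radius. The probability that all the $r_j$ are regular, have $\ell\ge\ell_0$ and lack $\mathcal P$ is at most $\beta^k$.

Outside the event of Lemma 3.1, at most $\lambda N/2$ radii are irregular. Put $j_0=\lceil\log_2(4\Lambda)\rceil$. Any set of more than $\lambda N/2$ dyadic radii has a subset of size at least $\lambda N/(2j_0)$ with the required spacing. The probability in the proposition is thus at most
$$e^{-3N}+2^N\beta^{\lambda N/(2j_0)}.$$
Choosing $\beta$ small completes the proof. ∎

Our first example is the *hitting property*, with $\Lambda=16$. It requires that all cells in the view have diameter less than $1/100$. It also requires that, for every path crossing $U$, the walk from any cell meeting $\{|w|=1/8\}$ hits the path before leaving $U$ with probability at least $p$.

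With positive probability, Brownian motion closes a loop around $U$ in a way that is stable under small perturbations. By Theorem 2.1 and (E5), there is a universal $p>0$ such that the hitting property holds w.h.p. at any fixed $(z,r)$.

## 4 Some results for spanning trees

### 4.1 Reduction to finitely many branches

The following is a version of Schramm's finiteness theorem [Sch00]. We follow his argument, using Proposition 3.2 in place of uniform random walk estimates.

**Lemma 4.1.** *Let $D\subset B(0,1/2)$ be a disc or annulus. Let $K$ be compact, with its closed $2\rho$-neighbourhood contained in $D\setminus\{0\}$. Let $X$ be a finite $\varepsilon$-dense subset of the $\rho$-neighbourhood of $K$, where $\varepsilon\le\rho$. Given the environment, the probability that the branch of some cell meeting $K$ travels distance $\rho$ before joining a branch from $X$ is at most*
$$C\Big(\frac{\operatorname{diam}K+\rho}{\varepsilon}\Big)^2e^{-c\rho/\varepsilon}+o(1),$$
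*with $c$ and $C$ universal.*

*Proof.* Put $\varepsilon_j=4^{-j}\varepsilon$ and $\rho_j=2^{-j}\rho$. Fix a small $\xi\in(0,q)$, and let $J$ be the last index with $\varepsilon_J\ge n^{-\xi}$. Let $X_0=X$. For $1\le j\le J$, let $X_j$ be a minimal $\varepsilon_j$-dense subset of the $\rho_j$-neighbourhood of $K$. Let $X_{J+1}$ consist of all cells meeting $K$; w.h.p. there are at most $n^2$ of them. By (E4), cell diameters are negligible compared with $\varepsilon_J$.

We seek distances $d_j$ with the following property:

$(*)$ From any vertex in the $\rho_j$-neighbourhood of $K$, the walk hits a branch from $X_j$ before moving distance $d_j$ with probability at least $p$.

For any fixed $j_1$, the hitting property gives $(*)$ w.h.p. for all $j\le j_1$, with $d_j=C\varepsilon_j$. We may assume here that $\varepsilon/\rho$ is small, since otherwise the lemma is trivial.

For $j_1<j\le J$, take $d_j=\varepsilon_j^{3/4}$. If $\xi$ is small, a Gaussian union bound shows that w.h.p. $\ell(z,r)\ge\ell_0$ for all $z\in X_j$, all dyadic $r\in[\varepsilon_J,|z|/4]$ and all these $j$. Apply Proposition 3.2 to the hitting property at each $z\in X_j$, with $\lambda=1/10$ and $N=\lfloor\log_2(1/\varepsilon_j)\rfloor$. It provides a view with this property at some radius in $[64\varepsilon_j,d_j/2]$, and so gives $(*)$. The total failure probability is at most $C\sum_{j>j_1}|X_j|\varepsilon_j^4$, which tends to $0$ as $j_1\to\infty$.

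Given the branches from $X_j$, generate a branch from $X_{j+1}$ by Wilson's algorithm. By repeated use of $(*)$, it travels distance $\rho_j/4$ before joining them with probability at most $Ce^{-c\rho_j/d_j}$. If this happens for no $j$ and no point of $X_{j+1}$, then every branch from $K$ joins a branch from $X$ within distance $\rho$.

Now sum over $j$ and $X_{j+1}$. The terms with $j\le j_1$ give the stated bound. The sum of the other terms tends to $0$ as $n\to\infty$ and then $j_1\to\infty$. ∎

### 4.2 Blocking an annulus

A set of edges *blocks* an open annulus if it has a connected subgraph whose cells lie in the annulus and include all cells meeting some concentric circle. This event is increasing and depends only on edges between cells in the annulus. Monotone annulus events were used to bound spanning tree crossings in [ABNW99].

A path in a tree intersects a subtree in a connected set. So if $T$ blocks an annulus, no path of $T$ can cross it and then cross back.

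**Lemma 4.2.** *Let $\zeta>0$. For every sufficiently large $A$ there is $\Lambda$ such that w.h.p.*
$$\mathbf P\big(F_U\text{ does not block }\{1/(4A)<|w|<1/4\}\ \big|\ \text{environment}\big)\le A^{-3/4+\zeta}.$$

*Proof.* Dilate by $4$, so that the annulus has radii $r=1/A$ and $1$. For dyadic $s\in[8r,1/64]$, consider the branches of the cells meeting $\{|w|=s\}$. Let $I_s$ be the event that one of them meets $\overline B(0,r)$. Let $O_s$ be the event that two of them are disjoint until they reach the boundary.

If neither event holds, the union of these branches, without their endpoints on the boundary, blocks the annulus. Suppose that the annulus is not blocked, and consider the largest $s$, if any, for which $I_s$ holds. We find that one of the following events occurs:
$$O_{8r},\qquad I_{1/64},\qquad I_s\cap O_{2s}\ \text{ for some }s.$$

For each $s$, apply Lemma 4.1 with $K=\{s\le|w|\le2s\}$, $\rho=s/4$ and $\varepsilon=sA^{-\zeta/5}$. The net has $O(A^{2\zeta/5})$ points, and the error is smaller than any power of $1/A$, plus $o(1)$. Outside this error, $I_s\cap O_{2s}$ implies that there are net points $x,y$ such that
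$$\text{the branch of $x$ meets }\overline B(0,r)\text{, and the branch of $y$ is disjoint from it.} \tag{4.1}$$
Indeed, of two disjoint branches, at most one can join the branch of $x$.

Generate these two branches by Wilson's algorithm. By taking $\Lambda$ large after $A$, we make the probability that either walk visits the hole of $U$ at most $1/A+o(1)$. We may therefore replace $U$ by $\mathbb D$.

Let $\Gamma$ be radial $\mathrm{SLE}_2$ towards $x$, and $W$ an independent Brownian motion from $y$ stopped on $\partial\mathbb D$. If $W$ hits $\Gamma$, it immediately surrounds the hitting point by small loops. By (E5), an approximating walk must then hit an approximating branch. Theorem 2.1 thus bounds the limiting probability of (4.1) by
$$\mathbf P\big(\Gamma\cap\overline B(0,r)\ne\emptyset,\ W\cap\Gamma=\emptyset\big).$$

Let $\tau$ be the time at which $\Gamma$ hits $B(x,8s)$. Since $|x-y|\le5s$, Harnack's inequality and (S1) give
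$$\mathbf P(W\cap\Gamma[0,\tau]=\emptyset)\le Cs^{3/4}.$$
Given $\Gamma[0,\tau]$, map its complement conformally to $\mathbb D$, sending $x$ to $0$. We have $3s/4\le|x|\le9s/4$. By Koebe's theorems, $B(0,r)$ is sent into a ball of radius $Cr/s$ whose centre has modulus in $[c,1/2]$. By (S2), the rest of $\Gamma$ hits $\overline B(0,r)$ with conditional probability at most $C(r/s)^{3/4}$.

So (4.1) has probability at most $Cr^{3/4}+o(1)$. The events $O_{8r}$ and $I_{1/64}$ are handled by the first and second estimate alone. Summing over scales and net points gives $CA^{-3/4+4\zeta/5}\log A+o(1)$, which suffices. ∎

### 4.3 Thick points on tree paths

Fix a small $\zeta>0$ and put $m=\lceil A^{a(Q-a)-\zeta}\rceil$. An *$s$-family* on a path is a set of $m$ points at mutual distance at least $10s/A$. Each point $w$ must lie in a cell of the path of diameter at most $s/A$, and satisfy
$$h_{s/A}(w)-h_s(w)\ge(a-\zeta)\log A. \tag{4.2}$$

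Let $D=B(x,s)$ and $K=\overline B(x,s/2)$. A *crossing* is a path of diameter at least $s/4$ all of whose cells meet $K$. Call $F\subset E(D)$ *rich* if, for every acyclic $F'$ with $F\subset F'\subset E(D)$, every crossing in $F'$ carries an $s$-family in $D$. Quantifying over $F'$ makes richness an increasing event.

**Lemma 4.3.** *If $\overline B(x,2s)\subset B(0,1/2)\setminus\{0\}$, then*
$$\lim_{A\to\infty}\limsup_{n\to\infty}\mathbf P(F_D\text{ is not rich})=0.$$

*Proof.* Fix $\beta>0$. By Lemma 4.1 there is $k$ such that, with probability at least $1-\beta-o(1)$, the cells meeting $K$ lie in at most $k$ trees of $F_D$.

Let $\omega$ be a crossing in an acyclic $F'\supset F_D$. Its intersection with each of these trees is a path, and that path consists of at most two segments of branches. So $\omega$ contains a segment of a branch of diameter at least $s/(8k)-o(1)$.

Apply Lemma 4.1 again, with $\rho=s/(40k)$. It gives a fixed finite set $X$ such that, outside a further event of probability $\beta+o(1)$, every such $\omega$ contains a segment of diameter at least $s/(20k)$ of a branch from $X$.

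Each branch from $X$ converges to an $\mathrm{SLE}_2$ independent of $h$. Divide this curve into finitely many arcs of diameter at most $s/(100k)$, independently of $h$. Any subarc of diameter at least $s/(25k)$ contains one of them.

By (S3) and (S4), the $a$-thick points on each arc have dimension $5/4-a^2/2=a(Q-a)$. This set is a countable union of sets on which $h_r(w)\ge(a-\zeta/2)\log(1/r)$ for all $r$ below a fixed threshold. One of these sets has Hausdorff dimension, and hence lower box dimension, greater than $a(Q-a)-\zeta$.

Therefore, almost surely, for all large $A$ each arc contains $m$ points satisfying (4.2) and the separation condition with strict inequalities. For fixed $A$, circle averages are continuous in their centres, so nearby points of the discrete branch satisfy the same inequalities. The double limit is thus at most $2\beta$, and $\beta$ was arbitrary. ∎

## 5 The growth exponent

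In Sections 5.1 and 5.2 we work on $G_n$, with
$$N=\lceil2\log_2n\rceil,\qquad \mathcal Z=2^{-N}\mathbb Z^2\cap\{0<|z|\le1/2\}.$$
Since $4^Ne^{-3N}\to0$, the conclusions of Lemma 3.1 and Proposition 3.2 hold w.h.p. simultaneously for all $z\in\mathcal Z$.

### 5.1 The upper bound

Call a vertex with position $w$ a *trunk vertex* if it lies on a path of $T$ whose two ends are at distance at least $|w|/2$ from $w$.

**Proposition 5.1.** *For every $\zeta>0$ there is $\xi>0$ such that w.h.p. at most $n^{\nu+10\zeta}$ trunk vertices have positions in $\{n^{-\xi}\le|w|\le1/4\}$.*

*Proof.* We may assume $\zeta<1/4$. Take $\xi<\min(\zeta,q/2)$, and take $A,\Lambda$ from Lemma 4.2. The inequality in that lemma is a property of the view. Apply Proposition 3.2 to it with $\lambda=\zeta/\log_2A$. We work on the event, determined by the environment, that its conclusion holds throughout $\mathcal Z$ and that (E4) holds.

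Let $r_*$ be the largest dyadic number not exceeding $n^{-\xi}/16$. For $z\in\mathcal Z$ with $|z|\ge n^{-\xi}/2$, let $S_z$ be the square of side $2^{-N}$ centred at $z$. Let $\sigma_z$ be the largest dyadic $r\in[2^{-N},r_*]$ with $\ell(z,r)<\ell_0$, and put $\sigma_z=2^{-N}$ if there is none.

Suppose that the cell of a trunk vertex being counted meets $S_z$. Then $T$ blocks none of the disjoint annuli
$$\{r/(4A)<|w-z|<r/4\},\qquad r=r_*A^{-j}>4A\sigma_z,\quad j\ge0.$$
All but $\lambda N$ of these radii have the property. By (T1) and (T2), the conditional probability that none of the annuli is blocked is at most
$$CA^{\lambda N}(\sigma_z/r_*)^{3/4-\zeta}\le Cn^{5\zeta}\sigma_z^{3/4}.$$
Each cell has mass $1/n$. So the conditional mean of the number of vertices being counted is at most
$$Cn^{1+5\zeta}\sum_z\mu(S_z)\,\sigma_z^{3/4}. \tag{5.1}$$

We finish with the Gaussian computation underlying the continuum KPZ formula [DS11]. Put $b=\gamma-a>0$. If $\sigma_z=r>2^{-N}$, then $e^{b(\ell_0-\ell(z,r))}\ge1$. The variance of $h^0_r(z)$ is $\log(1/r)$, and so is its covariance with $h^0$ at any point of $S_z$. The logarithmic singularity multiplies $\mu$ by at most $Cn^{4\xi}$ on $S_z$, and it increases $\ell$. Hence
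$$\mathbf E\big[\mu(S_z)\,r^{3/4};\ \sigma_z=r\big]\le Cn^{4\xi}\,4^{-N}\,n^{-b/\gamma}\,r^{\,3/4-bQ+b\gamma-b^2/2}.$$
By (2.1), the exponent of $r$ is zero and $b/\gamma=1-\nu$. The case $\sigma_z=2^{-N}$ contributes at most $Cn^{4\xi}4^{-N}n^{-3/2}$.

Summing over $r$ and $z$ shows that (5.1) has mean at most $CNn^{\nu+9\zeta}$. Markov's inequality completes the proof. ∎

### 5.2 The lower bound

The construction below is a hierarchical subdivision of a curve, in the spirit of [AB99].

**Proposition 5.2.** *For every $\nu'<\nu$, w.h.p. every path of $T$ crossing $\{1/8\le|w|\le1/4\}$ has at least $n^{\nu'}$ vertices.*

*Proof.* We choose $\zeta$ small, then $\lambda$ small, then $A$ large. Call $s$ *productive at $z$* if every path of $T$ that meets $B(z,10s)$ and leaves $B(z,20s)$ carries an $s$-family in $B(z,20s)$.

**Step 1: most scales are productive.** Take $\Lambda=16$, and let $\delta$ be given by Proposition 3.2 with $\lambda/2$ in place of $\lambda$. Choose $\delta'>0$ with $2(\delta')^{\lambda/2}\le e^{-3}$.

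In the view at $(z,128s)$, take a fixed finite $s/8$-dense set of points $x$ on $\partial B(z,15s)$. Let $\mathcal P$ be the property that all cells in the view have diameter at most $s/A$ and
$$\sum_x\mathbf P(F_{B(x,s)}\text{ is not rich}\mid\text{environment})\le\delta'.$$
By Lemma 4.3 and Markov's inequality, $\mathcal P$ satisfies the hypothesis of Proposition 3.2 once $A$ is large.

Suppose that the view has $\mathcal P$. If $T$ is rich in all the discs $B(x,s)$, then $s$ is productive. The failure of richness in some disc is decreasing, and by (T1) it has conditional probability at most $\delta'$. For distinct dyadic $s$, these failures depend on disjoint edge sets. By (T2), at least $\lambda N/2$ of them occur with probability at most $2^N(\delta')^{\lambda N/2}\le e^{-3N}$.

Thus w.h.p. the following three statements hold for every $z\in\mathcal Z$ with $1/8\le|z|\le1/4$.

- (i) At most $\lambda N$ dyadic $s\in[2^{-N},2^{-12}]$ are unproductive at $z$ and satisfy $\ell(z,128s)\ge\ell_0$.
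- (ii) $\sum_{r\in\mathcal R(z,N)}\Theta(z,r)^2\le C_0N$.
- (iii) $\ell(z,2^{-6})\ge\gamma^{-1}\log n-\sqrt N$.

The rest of the proof is deterministic.

**Step 2: chains of points.** Let $\omega$ be a path as in the statement. Choose a point $z_0$ on it with $|z_0|=3/16$, and set $r_0=2^{-6}$.

Given $(z_j,r_j)$, test the scales $r_j/64,\ r_j/128,\dots$ in turn. Stop at the first scale $s_j$ for which $\omega$ carries an $s_j$-family in $B(z_j,30s_j)$, and fix one such family. The scales tested before $s_j$ are *skipped*. Let $z_{j+1}$ be any point of the family, and put $r_{j+1}=s_j/A$. Along any such chain,
$$|z_i-z_j|\le31s_j<r_j/2\qquad\text{for }i>j. \tag{5.2}$$

We claim that every chain can be continued for
$$k=\Big\lfloor\frac{(1-\zeta)\log n}{\gamma(Q-a+\zeta)\log A}\Big\rfloor$$
steps with fewer than $2\lambda N$ skips in total. By (2.1), $k\log_2A\le N/2$. We take $A$ large enough that $20(k+1)\le\lambda N$ for large $n$.

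Suppose that the claim fails. Stop a chain when its number of skips first reaches $2\lambda N$, during the search at $z_j$ for some $j<k$. For small $\lambda$, all scales used so far are much larger than $2^{-N}$. Let $z\in\mathcal Z$ be nearest to $z_j$, and write $\ell(s)=\ell(z,s)$ and $\Theta(s)=\Theta(z,s)$.

We first bound $\ell$ from below. For each dyadic scale,
$$|\ell(s)-\ell(s/2)|\le\Theta(s)+Q\log2.$$
For $i<j$ we have $|z-z_{i+1}|\le r_{i+1}$ by (5.2), so (4.2) gives
$$\ell(r_{i+1})\ge\ell(s_i)-(Q-a+\zeta)\log A-\Theta(s_i)-\Theta(r_{i+1}).$$
Use the second inequality from each $s_i$ to $r_{i+1}$, and the first everywhere else. The error terms involve at most $3\lambda N$ scales, each a bounded number of times. By (ii) and Cauchy–Schwarz, their sum is at most $C\sqrt\lambda\,N$, where $C$ depends only on $\gamma$. Together with (iii), this shows that every skipped scale $s$ satisfies
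$$\ell(128s)\ge\zeta\gamma^{-1}\log n-\sqrt N-C\sqrt\lambda\,N\ge\ell_0,$$
provided that $\lambda$ is small in terms of $\zeta$ and $n$ is large.

Next, suppose that $s\ge4s_i$ is skipped at a step $i<j$. By (5.2), $|z-z_i|<10s$. If $s$ were productive at $z$, then $\omega$ would carry an $s$-family in $B(z_i,30s)$, and $s$ would not have been skipped. Hence $s$ is unproductive at $z$. The same holds for all scales skipped at step $j$.

This argument omits at most one skipped scale per step. We have found at least $2\lambda N-k>\lambda N$ scales of the kind counted in (i). This contradiction proves the claim.

**Step 3: counting vertices.** There are $m^k$ chains of length $k$. If two chains first differ at index $j$, then by (5.2) their endpoints are at least $9r_j$ apart. Each endpoint lies in a cell of $\omega$ of diameter at most $r_j$. So these cells are distinct, and $\omega$ has at least $m^k$ vertices. Finally,
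$$\liminf_{n\to\infty}\frac{\log m^k}{\log n}\ge\frac{(1-\zeta)\big(a(Q-a)-\zeta\big)}{\gamma(Q-a+\zeta)},$$
and the right side tends to $a/\gamma=\nu$ as $\zeta\to0$. ∎

### 5.3 Deriving the exponents of the map

We return to $G=G_1$ and write $V_n=[-n,n]\cap\mathbb Z$. The curve $\eta$ is continuous and tends to infinity in both time directions. By (E2), for fixed $\zeta>0$ and $M<\infty$, w.h.p.
$$\begin{gathered}\text{every cell meeting }B(0,R_{n^{1-\zeta}})\text{ belongs to }V_{n-1},\\ \text{and every cell of }V_n\text{ lies in }B(0,R_{n^{1+\zeta}}/M).\end{gathered} \tag{5.3}$$

**Lemma 5.3.** *For every $\zeta>0$, the following hold w.h.p.*

1. *Every path of $T$ from $0$ to the complement of $V_{n-1}$ has at least $n^{\nu-\zeta}$ steps.*
2. *The set $V_n$ contains at most $n^{\nu+\zeta}$ trunk vertices.*
3. *There is a subtree $H$ of $T$, contained in $V_{n^{1+\zeta}}\setminus V_n$, that meets every path of $G$ from $V_n$ to the complement of $V_{n^{1+\zeta}}$.*

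*Proof.* Let $\zeta'$ be small in terms of $\zeta$. Part 1 follows from (5.3) and Proposition 5.2, applied to $R_b^{-1}G_1$ with $b=n^{1-\zeta'}$.

For part 2, take $\xi$ from Proposition 5.1 with parameter $\zeta'$. That proposition bounds the number of trunk vertices in $\{b^{-\xi}R_b\le|w|\le R_b/4\}$. Apply it with $b=n^{(1+\zeta')(1-u)^j}$ for $j=0,1,\dots$, stopping once $b\le n^{\zeta'}$. For small fixed $u>0$, this is a bounded number of annuli, and by (E2) consecutive ones overlap w.h.p. By (5.3), they cover all positions of $V_n$ except for at most $3n^{2\zeta'}$ near the origin. This gives part 2.

For part 3, put $R=R_{n^{1+\zeta'}}$. By Lemma 4.2 and (T1), $T$ blocks $\{R/(4A)<|w|<R/4\}$ with probability at least $1-A^{-1/2}-o(1)$. By (5.3), the blocking subtree has the required properties. Now let $A\to\infty$. ∎

Part 3 rules out bi-infinite paths, so it also confirms that $T$ is one-ended.

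*Proof of Theorem 1.1.* The variable $\operatorname{Gr}(n)$ has the law of the tree distance $d_T(0,n)$. Both lower bounds follow from part 1 of Lemma 5.3. Every vertex on the infinite path from $0$ is a trunk vertex, so part 2 gives the upper bound for $\operatorname{Gr}^\infty(n)$.

Fix $v\in V_n$. By part 3, w.h.p. the path of $T$ from $0$ to $v$ stays in $V_{n^{1+\zeta}}$. A vertex of this path that is at least as close to $\eta(0)$ as to $\eta(v)$ is a trunk vertex. Every other vertex of the path is a trunk vertex of the map re-centred at $v$. By (E2), part 2 applies to both maps. As $\zeta$ is arbitrary, we obtain, for every $\zeta>0$,
$$\inf_{v\in V_n}\mathbf P\big(d_T(0,v)\le n^{\nu+\zeta}\big)\longrightarrow1. \tag{5.4}$$
Taking $v=n$ finishes the proof. ∎

*Proof of Theorem 1.2.* By (5.4) and Markov's inequality, w.h.p. $|B_T(n^{\nu+\zeta})|\ge n$. By part 1 of Lemma 5.3, w.h.p. $B_T(n^{\nu-\zeta})\subset V_n$. This proves the volume estimate.

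Let $p_j=\mathbf P(X_j=0\mid T)/\deg_T(0)$. The variational formula for the resolvent gives
$$g(t):=\sum_{j\ge0}(1+1/t)^{-j-1}p_j=\sup_{f\ne0}\frac{f(0)^2}{\sum_{xy\in T}(f(x)-f(y))^2+t^{-1}\sum_x\deg_T(x)f(x)^2}.$$
Put $t=n^{1+\nu}$. Suppose that $f(0)=1$. If $f\le1/2$ somewhere in $B_T(n^{\nu+\zeta})$, the first sum in the denominator is at least $n^{-\nu-\zeta}/4$. Otherwise the second sum is w.h.p. at least $n/4$. Hence $g(t)\le4n^{\nu+\zeta}$ w.h.p.

For the reverse bound, let $f$ decrease linearly from $1$ to $0$ along the path from $0$ to the subtree $H$, and be constant across all other edges. By Lemma 5.3, w.h.p. the two sums are at most $n^{-\nu+\zeta}$ and $Cn^{1+\zeta}$. Hence $g(t)\ge cn^{\nu-\zeta}$, and so $g(t)\approx t^{\nu/(1+\nu)}$.

The sequence $p_{2j}$ is nonincreasing and the odd terms vanish. It follows that
$$c\,t\,p_{2t}\le g(t)\qquad\text{and}\qquad g(t^{1+\zeta})\le Cg(t)+t^{1+\zeta}p_{2t}.$$
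In the second inequality, $g(t)/g(t^{1+\zeta})\to0$ in probability. Since $\zeta$ is arbitrary, the two inequalities give $p_{2t}\approx t^{-1/(1+\nu)}$. ∎

## References

- [AB99] M. Aizenman and A. Burchard. Hölder regularity and dimension bounds for random curves. *Duke Math. J.* 99 (1999).
- [ABNW99] M. Aizenman, A. Burchard, C. M. Newman and D. B. Wilson. Scaling limits for minimal and random spanning trees in two dimensions. *Random Structures Algorithms* 15 (1999).
- [Aru15] J. Aru. KPZ relation does not hold for the level lines and $\mathrm{SLE}_\kappa$ flow lines of the Gaussian free field. *Probab. Theory Related Fields* 163 (2015).
- [BC13] I. Benjamini and N. Curien. Simple random walk on the uniform infinite planar quadrangulation: subdiffusivity via pioneer points. *Geom. Funct. Anal.* 23 (2013).
- [Bef08] V. Beffara. The dimension of the SLE curves. *Ann. Probab.* 36 (2008).
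- [BM11] M. T. Barlow and R. Masson. Spectral dimension and random walks on the two dimensional uniform spanning tree. *Comm. Math. Phys.* 305 (2011).
- [DMS21] B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. *Astérisque* 427 (2021).
- [DS11] B. Duplantier and S. Sheffield. Liouville quantum gravity and KPZ. *Invent. Math.* 185 (2011).
- [FM92] T. Feder and M. Mihail. Balanced matroids. *Proc. 24th STOC* (1992).
- [Gar13] C. Garban. Quantum gravity and the KPZ formula. Séminaire Bourbaki, exposé 1052. arXiv:1206.0212.
- [GHM20] E. Gwynne, N. Holden and J. Miller. An almost sure KPZ relation for SLE and Brownian motion. *Ann. Probab.* 48 (2020).
- [GMS19] E. Gwynne, J. Miller and S. Sheffield. Harmonic functions on mated-CRT maps. *Electron. J. Probab.* 24 (2019).
- [GMS21] E. Gwynne, J. Miller and S. Sheffield. The Tutte embedding of the mated-CRT map converges to Liouville quantum gravity. *Ann. Probab.* 49 (2021).
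- [GP21] E. Gwynne and J. Pfeffer. External diffusion-limited aggregation on a spanning-tree-weighted random planar map. *Ann. Probab.* 49 (2021).
- [Ken00] R. Kenyon. The asymptotic determinant of the discrete Laplacian. *Acta Math.* 185 (2000).
- [KPZ88] V. G. Knizhnik, A. M. Polyakov and A. B. Zamolodchikov. Fractal structure of 2D quantum gravity. *Modern Phys. Lett. A* 3 (1988).
- [LP16] R. Lyons and Y. Peres. *Probability on Trees and Networks.* Cambridge University Press, 2016.
- [LSW01] G. F. Lawler, O. Schramm and W. Werner. Values of Brownian intersection exponents II: plane exponents. *Acta Math.* 187 (2001).
- [Mas09] R. Masson. The growth exponent for planar loop-erased random walk. *Electron. J. Probab.* 14 (2009).
- [MQ20] J. Miller and W. Qian. The geodesics in Liouville quantum gravity are not Schramm–Loewner evolutions. *Probab. Theory Related Fields* 177 (2020).
- [MZ19] B. Mackey and D. Zhan. Multipoint estimates for radial and whole-plane SLE. *J. Stat. Phys.* 175 (2019).
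- [RV11] R. Rhodes and V. Vargas. KPZ formula for log-infinitely divisible multifractal random measures. *ESAIM Probab. Stat.* 15 (2011).
- [Sch00] O. Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. *Israel J. Math.* 118 (2000).
- [SW01] S. Smirnov and W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).
- [You48] J. W. T. Youngs. Homeomorphic approximations to monotone mappings. *Duke Math. J.* 15 (1948).
- [YY11] A. Yadin and A. Yehudayoff. Loop-erased random walk and Poisson kernel on planar graphs. *Ann. Probab.* 39 (2011).
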